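\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}
\newcommand{\IR}{\mathbb R}
\newcommand{\IC}{\mathbb C}
\newcommand{\IS}{\mathbb S}
\newcommand{\IB}{\mathbb B}
\newcommand{\IE}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\bA}{\mathbf A}
\newcommand{\bE}{\mathbf E}
\newcommand{\bG}{\mathbf G}
\newcommand{\bS}{\mathbf \Sigma}
\newcommand{\cc}{\mathsf c}
\newcommand{\tA}{\tilde A}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\tg}{\theta\cdot\nabla}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Op}{\operatorname{Op}}
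\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Self-Averaged Scaling Limit for the Resonances of a Random Medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the scattering resonances of a bounded sample of a weak, time-independent Gaussian random medium in dimension $d\ge2$ under the radiative transfer scaling. We show that the decay rate of the longest-lived resonance converges to the escape rate of the radiative transfer equation, and that the distribution of the resonances in the complex plane is self-averaging. The limit is a Weyl law whose phase-space density is determined by the unique nontrivial solution of a nonlinear transfer equation.
\end{abstract}
\maketitle

\section{Introduction}

The equation
\begin{equation}\label{helm}
\Delta\Psi+k^2\Psi+\ep\chi(\ep^2x)V(x)\Psi=0,\qquad x\in\IR^d,\quad d\ge2,
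\end{equation}
models a time-harmonic wave, or a quantum particle of energy $k^2$, scattered by a finite piece of a random medium. Here $V$ is a homogeneous random field, $\ep\ll1$ is its strength, and the envelope $\chi$ gives the shape of the sample. For $k\approx1$ both the mean free path and the size of the sample are of order $\ep^{-2}$. This is the radiative transfer scaling. Measuring lengths in units of the sample we obtain the operator
\begin{equation}\label{P}
P=-h^2\Delta-Y,\qquad Y(x)=\sqrt h\,\chi(x)V(x/h),\qquad h=\ep^2 .
\end{equation}

Radiative transfer describes the energy of a wave prepared without knowledge of the medium \cite{RPK}. In the parabolic approximation Fannjiang \cite{Fa} showed, for a wide family of scalings, that this description is self-averaging: it holds in a single realization.

In this paper we ask what radiative transfer says about the modes of a single realization. As the sample is open, its modes are resonances. They are made by interference and depend on every detail of $V$, so limit theorems for a given incident wave do not locate them. We show that their distribution is nevertheless deterministic in the limit, and we determine it. No parabolic approximation is made.

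\section{Resonances and time reversal}

The resonances of $P$ are the poles, counted with multiplicity, of the continuation of $(P-z)^{-1}:L^2_{\rm comp}\to L^2_{\rm loc}$ from $\im z>0$ across the positive axis \cite{DZ}. We write those near $z=1$ as
\[
z_j=1+h\zeta_j,\qquad \zeta_j=\omega_j-i\al_j,\qquad\al_j\ge0 .
\]
Thus $\omega_j$ is the detuning, and $\al_j$ is the rate at which the mode loses energy when the wave speed is normalized to one. The sample has on the order of $h^{1-d}$ states per unit of $\omega$.

A resonant state is purely outgoing. Its complex conjugate is purely incoming and solves the equation with a uniform absorption of rate $\al_j$. Time reversal therefore turns a mode that starts to lase at the gain $\al_j$ into a wave that is perfectly absorbed at the loss $\al_j$ \cite{CGCS}.

Letokhov \cite{Le} computed the lasing threshold of a random medium by neglecting interference and balancing the gain against the escape of energy. The threshold of the wave equation is the smallest $\al_j$. One consequence of our results is that the two thresholds agree in the limit.

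\section{Assumptions}

\begin{assumption}
$V$ is a real, centered, homogeneous Gaussian field with
\[
\IE[V(x)V(y)]=\int e^{iq\cdot(x-y)}\Phi(q)\,dq .
\]
The spectral density $\Phi$ is even and smooth, and $|\partial^\beta\Phi(q)|\le C_\beta\langle q\rangle^{-s_1}$ for all $\beta$ and some $s_1>d$.
\end{assumption}

\begin{assumption}
$\Phi(q)\ge c\langle q\rangle^{-s_2}$ for some $c>0$ and $s_2<\infty$.
\end{assumption}

Both hold for the von K\'arm\'an spectra $\Phi(q)=C(q_0^2+|q|^2)^{-s/2}$, $s>d$.

\begin{assumption}
$\chi\ge0$ is smooth, not identically zero, and compactly supported in the open unit ball.
\end{assumption}

We write $\Omega=\{\chi>0\}$, $\IB$ for the closed unit ball, and $\IS$ for the unit sphere with its surface measure $d\theta$. We set $\ell=\log(1/h)$. An event has \emph{overwhelming probability} if its complement has probability $O(h^n)$ for every $n$. By Borell's inequality on unit cubes and a union bound, this is the case for
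\[
\cG=\Big\{\sup_{x\in\IB}|V(x/h)|\le\ell\Big\}.
\]

\section{Main results}

The differential and total cross-sections are
\[
\sigma(\theta,\theta')=\frac\pi2\Phi(\theta-\theta'),\qquad \bar\sigma(\theta)=\int_\IS\sigma(\theta,\theta')\,d\theta' ,
\]
and $\sigma f$ stands for $\int\sigma(\theta,\theta')f(x,\theta')d\theta'$. The radiative transfer equation is
\begin{equation}\label{rte}
\partial_tW+\tg W=\chi^2(\sigma W-\bar\sigma W).
\end{equation}
The function $e^{-\al t}f$ solves (\ref{rte}) with no incoming radiation if and only if $f=\cK_\al f$, where
\[
\cK_\al f(x,\theta)=\int_0^\infty\exp\Big(\al t-\bar\sigma(\theta)\int_0^t\chi^2(x-t'\theta)dt'\Big)(\chi^2\sigma f)(x-t\theta,\theta)\,dt .
\]
Let $r_\al=\lim_n\|\cK_\al^n1\|_\infty^{1/n}$ be the spectral radius of $\cK_\al$ on $C(\IB\times\IS)$. It is nondecreasing and log-convex in $\al$. We have $r_0<1$ because $\sup\cK_01<1$. Paths that alternate between two separated balls in $\Omega$ show that $r_\al\to\infty$ as $\al\to\infty$. So there is exactly one $\al_c>0$ with $r_{\al_c}=1$. It is the \emph{escape rate} of (\ref{rte}).

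Our first result is that no mode outlives the classical energy.

\begin{theorem}\label{thm1}
Let Assumptions 1, 2, 3 hold, and let $L<\infty$ and $\al_0<\al_c$. With overwhelming probability $P$ has no resonance with $|\zeta_j|\le L$ and $\al_j\le\al_0$.
\end{theorem}

Beyond $\al_c$ the linear equation has to be replaced. For $a\ge0$ put
\[
b(x,\theta)=a(x,-\theta),\qquad
\cC(a)=\int_\IS\sigma(\theta,\theta')\,(a'-a)\,\frac{1+ab'}{1+a'b'}\,d\theta' ,
\]
where a prime means evaluation at $(x,\theta')$. Thus $b$ is the time reversal of $a$. Consider
\begin{equation}\label{nl}
\tg a=\al a+\chi^2\cC(a)\quad\hbox{in }\IB\times\IS,\qquad a=0\quad\hbox{for }|x|=1,\ x\cdot\theta<0 .
\end{equation}
Solutions are understood to be nonnegative, continuous, and $C^1$ along rays.

\begin{theorem}\label{thm2}
Let Assumptions 1, 2, 3 hold. Eq.~(\ref{nl}) has no nonzero solution if $\al\le\al_c$, and exactly one if $\al>\al_c$. Set $n(\al)=0$ in the first case and
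\begin{equation}\label{n}
n(\al)=\int_\IB\int_\IS\frac{ab}{1+ab}\,d\theta\,dx
\end{equation}
in the second. Then $n$ is continuous, and strictly increasing on $[\al_c,\infty)$. If $\Omega$ is convex, then $n(\al)\to|\Omega||\IS|$ as $\al\to\infty$.
\end{theorem}

We can now state the main result.

\begin{theorem}\label{thm3}
Let Assumptions 1, 2, 3 hold. For every $f\in C_c(\IC)$,
\begin{equation}\label{weyl}
h^{d-1}\sum_jf(\zeta_j)\longrightarrow\frac1{2(2\pi)^d}\iint f(\omega-i\al)\,d\omega\,dn(\al)
\end{equation}
in probability as $h\to0$.
\end{theorem}

The three theorems together give the following.

\begin{cor}
For every bounded open interval $I\ne\emptyset$ and every $\al$, in probability,
\[
\min\{\al_j:\omega_j\in I\}\to\al_c,\qquad
h^{d-1}\#\{j:\omega_j\in I,\ \al_j\le\al\}\to\frac{|I|\,n(\al)}{2(2\pi)^d}.
\]
\end{cor}

With $|\Omega||\IS|$ in place of $n(\al)$, the last expression is the Weyl term of the closed domain $\Omega$. So the modes with decay rate below $\al$ fill the fraction $ab/(1+ab)$ of phase space, and for a convex sample the limit accounts for all the states.

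The linear Boltzmann equation for time-independent potentials was derived in \cite{Sp}, \cite{EY}. More recently \cite{BDH} used matrix concentration and self-consistent equations to prove diffusion for the Anderson model. These works do not treat resonances. The resonances of large one-dimensional samples, where waves are localized, were described in \cite{Kl}. Sj\"ostrand \cite{Sj2} proved a Weyl law for a class of randomly perturbed potentials. It counts resonances in a strip much wider than $h$ and does not resolve their decay rates.

For disordered samples the distribution of decay rates has been studied by numerical and field-theoretic methods, see \cite{Ko}. A gap is known from random matrix models \cite{HILSS}. In chaotic scattering the role of the classical escape rate was observed in \cite{LSZ}, and the corresponding gap for hyperbolic surfaces is the conjecture of \cite{JN}. That gap was obtained for random covers in \cite{CMN}. Theorem~\ref{thm1} is its counterpart for random media, and Theorem~\ref{thm3} shows that it is sharp. To our knowledge neither the gap nor the distribution of decay rates had been determined for (\ref{helm}).

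\begin{remark}
The optical thickness is arbitrary but fixed. Formally, in a thick sample $a\approx\tan(\vartheta/2)$, where $-\nabla\cdot\mathbf D\nabla\vartheta=\al\sin\vartheta$ with Dirichlet conditions and $\mathbf D$ is the diffusion tensor of (\ref{rte}). We do not prove this further limit.
\end{remark}

Our approach is to couple the wave to its time reversal with a small strength $\eta$, which is Girko's Hermitization \cite{Gi}. The mean Green's function of the coupled system obeys a matrix transport equation of Eilenberger type \cite{Ei}, and (\ref{nl}) is its Riccati form \cite{SM}. Such an equation was derived formally for transmission eigenvalues in \cite{GG}. We justify it by showing that, in a norm adapted to the energy shell, $Y$ is intrinsically free in the sense of \cite{BBH}. Finally we remove $\eta$. As in \cite{Sj1}, the last step rests on reciprocity and on a small random change of the potential; here it is carried out by an extremal argument.

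\section{Operator formulation}

Fix $L\ge8$ and let $\zeta=\omega-i\al$ with $|\zeta|\le L$. Constants may depend on $d,\Phi,\chi,L$, but not on $h,\zeta,\eta$. We write $D=-i\nabla$, $\Op(m)=m(x,hD)$ for the left quantization, and $H^s_h$ for the semiclassical Sobolev spaces. The trace norm is $\|\cdot\|_1$.

Let $F$ be smooth and convex, with $F=0$ on $\IB$ and $\nabla F=8Lx$ for $|x|\ge2$. Let $\Delta_F$ be the Laplacian on the contour $\{x+ih\nabla F(x)\}$ and set
\[
A^0=-h^2\Delta_F-1-h\zeta,\qquad A=A^0-Y .
\]
By complex scaling (\cite{SZ}, \cite[Section 4.5]{DZ}), the resonances with $|\zeta_j|\le L$ are the values of $\zeta$ at which $A:H^2\to L^2$ is not invertible, with their algebraic multiplicities. We have
\[
-h^2\Delta_F=-h^2\Delta-ih\Op(\kappa)+O(h^2),\qquad\kappa(x,\xi)=2\xi\cdot F''(x)\xi\ge0 .
\]
The remainder is a second order polynomial in $hD$ whose coefficients are smooth, and constant for $|x|\ge2$.

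Let $0\le\psi\le1$ be smooth and radial, equal to $1$ on $|x|\le2$ and to $0$ on $|x|\ge3$. Put
\[
B=\sqrt{8L}\,\psi(x)\psi(hD),\qquad K=hB^*B,\qquad\tA=A-iK .
\]
Note that $\|B\|^2_{HS}\lesssim h^{-d}$.

\begin{lemma}\label{coer}
Let $V$ be any function with $|V(x/h)|\le2\ell$ and $|\im V(x/h)|\le h$ on $\IB$. For small $h$,
\begin{equation}\label{tA}
\|\tA^{-1}\|_{L^2\to H^2_h}\lesssim h^{-1},\qquad\|1_{|hD|>2}\tA^{-1}\|_{L^2\to L^2}\lesssim h^{-1/2}\ell .
\end{equation}
The same holds for $\tA^*$, and for $A$ when $\zeta=2i$.
\end{lemma}

\begin{proof}
Let $\psi_1$ be a cutoff equal to $1$ near $\IS$ and supported in $1/2<|\xi|<2$. As a map $H^2_h\to L^2$, $\tA=-h^2\Delta-1+O(h^{1/2}\ell)$. Hence
\[
\|(1-\psi_1(hD))u\|_{H^2_h}\lesssim\|\tA u\|+h^{1/2}\ell\|u\| .
\]
The principal symbol of $-h^{-1}\im\tA$ is $\kappa+8L\psi^2(x)\psi^2(\xi)-\al$, which is at least $2$ for $1/2\le|\xi|\le2$. G\aa rding's inequality gives
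\[
h\|u\|^2\le\|u\|\|\tA u\|+Ch\|(1-\psi_1(hD))u\|^2_{H^1_h}.
\]
The two inequalities and their analogues for the adjoint prove (\ref{tA}). For $\al=-2$ the term $K$ is not needed.
\end{proof}

For $0\le\eta\le1$ we introduce
\[
\bA=\begin{pmatrix}A&-i\eta K\\-i\eta K&A^*\end{pmatrix},\qquad
\tilde\bA=\begin{pmatrix}\tA&0\\0&\tA^*\end{pmatrix},\qquad
J=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad J_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},
\]
and write $\bA^0$ for $\bA$ with $Y=0$. Scalar operators act componentwise.

The norm adapted to the energy shell is
\[
\|u\|_\cE=\|w(hD)^{-1/2}u\|_{L^2},\qquad w(\xi)=\big(\big||\xi|^2-1\big|+h\big)^{-1}.
\]
As sets, $\cE=H^1$ and $\cE^*=H^{-1}$. The inclusions $\cE\subset L^2\subset\cE^*$ have norm $h^{-1/2}$. We also write $\|\cdot\|_\cE$ for the norm of maps $\cE\to\cE^*$ and $\cE^*\to\cE$. For instance $\|K\|_\cE\lesssim1$.

We say that a symbol is $O(m(\xi))$ if it is the sum of a function of $\xi$ alone and a Schwartz function of $x$, the former and each Schwartz seminorm of the latter being $\lesssim m(\xi)$. No regularity in $\xi$ is required. Expanding in $e^{iq\cdot x}$ and using $w(\xi+hq)\lesssim\langle q\rangle^2w(\xi)$, we see that
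\begin{equation}\label{op}
\Op(O(1))\hbox{ is uniformly bounded on }L^2,\ \cE,\ \cE^*,\qquad\|\Op(O(w))\|_\cE\lesssim1 .
\end{equation}

Finally let $\cS[T]=\IE[YTY]$. Then
\begin{equation}\label{S}
\cS[\Op(G)]=h\chi\Op(\Phi*_\xi G)\chi,\qquad
\cS[T]=\chi\,O_{L^2\to L^2}(h\ell\|T\|_\cE)\,\chi\quad\hbox{for }T:\cE^*\to\cE .
\end{equation}
The first formula is read off from the kernels. The second follows from the first with $G=w$, the bound $\Phi*w\lesssim\ell$, and the Cauchy--Schwarz inequality.

\section{Proof of Theorem~\ref{thm1}}

\subsection{The regularized transfer equation}
On $\IR^d\times\IS$ consider
\begin{equation}\label{reg}
\tg a=(\al-\kappa)a+4L\eta\psi^2(x)(1-a^2)+\chi^2\cC(a),\qquad a(x-t\theta,\theta)=0\hbox{ for large }t .
\end{equation}
To $a\ge0$ we associate
\[
g=\frac1{1+ab}\begin{pmatrix}1-ab&2a\\2b&ab-1\end{pmatrix},\qquad Q=(\kappa-\al)J_3+8L\eta\psi^2J+\chi^2\sigma g .
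\]
The matrix $g$ has the eigenvectors $(1,b)$ and $(-a,1)$, with eigenvalues $1$ and $-1$. Eq.~(\ref{reg}) reads
\begin{equation}\label{ric}
\tg a=\tfrac12Q_{12}-Q_{11}a-\tfrac12Q_{21}a^2 .
\end{equation}
This says that the line spanned by $(-a,1)$ is transported by $\tg U=-QU/2$. Since $Q(x,-\theta)=Q(x,\theta)^T$, so is the line spanned by $(1,b)$. Hence $\tg g=-[Q,g]/2$.

\begin{lemma}\label{exist}
Eq.~(\ref{reg}) has a solution. All solutions satisfy $|\partial_x^\beta a|\le C_\beta e^{-c|x|}$ for every $\beta$, and they form an equicontinuous family, uniformly in $|\al|\le L$ and $0\le\eta\le1$.
\end{lemma}

\begin{proof}
Let $C_0=\max\sigma/\min\sigma$. Replace $\sigma g$ in $Q$ by a bounded real traceless matrix $q(x,\theta)$ with
\begin{equation}\label{cone}
q(x,-\theta)=q(x,\theta)^T,\qquad|q_{11}|\le\bar\sigma,\qquad0\le q_{12}\le C_0q_{21},
\end{equation}
and solve (\ref{ric}). Then $a\ge0$, and $\tg a\le Ca$ wherever $a^2\ge C_0$. For $|x|\ge3$ we have $Q=(16L-\al)J_3$. So $a\le C_1$, with $C_1$ independent of $q$.

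The resulting matrix $\sigma g$ again satisfies (\ref{cone}), because $\int g_{12}d\theta=\int g_{21}d\theta$. Moreover $(\sigma g)_{12}\le2C_1\bar\sigma$. Thus $q\mapsto\sigma g$ preserves a closed bounded convex subset of $L^2(\IB\times\IS)$. It is continuous there by Gronwall's inequality.

We use the averaging lemma \cite{GLPS}: if $g$ and $\tg g$ are bounded in $L^2(\IS;H^s_{\rm loc})$, then their averages against a bounded function of $\theta$ gain half a derivative, in the sense that $\sigma g(\cdot,\theta)$ is bounded in $H^{s+1/2}_{\rm loc}$. With $s=0$ it shows that the map is compact, and Schauder's theorem gives a fixed point.

Every solution satisfies (\ref{cone}) with $q=\sigma g$, so $a\le C_1$. Suppose that $Q(\cdot,\theta)$ is bounded in the algebra $H^s_{\rm loc}\cap L^\infty$, uniformly in $\theta$. For $x$ in a bounded set, solve $\tg U=-QU/2$ from $x-T\theta$ to $x$ with initial value $(0,1)$, where $T$ is large and fixed. The Dyson series converges in the algebra. Since $a$ is bounded, $U_2$ is bounded away from zero, and $a=-U_1/U_2$. Hence $g$ and $\tg g$ are bounded in $H^s_{\rm loc}$, and the averaging lemma raises $s$ by $1/2$.

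By induction all $x$-derivatives of $Q$ and $a$ are locally bounded. Also $Q$ is uniformly Lipschitz in $\theta$, which gives equicontinuity. The decay follows from the form of $Q$ for $|x|\ge3$.
\end{proof}

\subsection{The mean Green's function}
Fix a solution of (\ref{reg}) and define
\[
\bS=h\chi\Op(m)\chi,\qquad m(x,\xi)=m_0(\xi)+\frac{i\pi}2\int_\IS\Phi(\xi-\theta')g(x,\theta')\,d\theta',
\]
where $m_0(\xi)={\rm p.v.}\int\Phi(\xi-\xi')(|\xi'|^2-1)^{-1}d\xi'$. The symbol $m$ and all its derivatives are bounded.

\begin{lemma}\label{mean}
For small $h$ the operator $\bA^0-\bS$ has an inverse $\bG$, with $\|\bG\|_\cE\lesssim1$ and
\begin{equation}\label{dyson}
\bE:=\cS[\bG]-\bS=\chi\,O_{L^2\to L^2}(h^2\ell)\,\chi .
\end{equation}
Moreover $\|\bG-\Op(G)\|_\cE\lesssim h$ for a symbol $G=O(w)$ which satisfies
\begin{equation}\label{avg}
\int f(\xi)G(x,\xi)\,d\xi={\rm p.v.}\int\frac{f(\xi)\,d\xi}{|\xi|^2-1}+\frac{i\pi}2\int_\IS f(\theta)g(x,\theta)\,d\theta+O(h\ell).
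\end{equation}
This holds with all $x$-derivatives, uniformly for $f$ bounded in $W^{1,\infty}\cap L^1$.
\end{lemma}

\begin{proof}
On $|\xi|=1$ the principal symbol of $h^{-1}(-h^2\Delta-1-\bA^0+\bS)$ is $\mu=\omega+\chi^2m_0+iQ$. Let $U(t,x,\theta)$ be the propagator of $\tg U=i\mu U/2$ from $x-t\theta$ to $x$, and set
\[
\Gamma(x,\theta,s)=\frac i2\int_\IR e^{-its/2}\,k(t,x,\theta)\,dt,\qquad k=\tfrac12\big(g(x,\theta)+\operatorname{sgn}t\big)U(t,x,\theta).
\]
On each of the two invariant lines $U$ acts by the exponential of a scalar integral, whose integrand is constant outside $|x|\le3$. It decays downstream on $(1,b)$ and upstream on $(-a,1)$. By Lemma~\ref{exist}, $k$ and its derivatives in $x$ and in $t\ne0$ are therefore $O(e^{-c|t|})$. After subtracting the value at $x=\infty$ they are $O(e^{-c|t|-c|x|})$.

At $t=0$ the function $k$ has jump $1$ and mean value $g/2$. Hence
\[
(s-2i\tg-\mu)\Gamma=1,\qquad\Gamma-\frac1{s-i}=O(\langle s\rangle^{-2}),\qquad\int\Big(\Gamma-\frac1{s-i}\Big)ds=i\pi(g-1).
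\]
Put $G(x,\xi)=h^{-1}\Gamma(x,\xi/|\xi|,(|\xi|^2-1)/h)$, so that $G=O(w)$. Formula (\ref{avg}) holds for $(|\xi|^2-1-ih)^{-1}$ with $1$ in place of $g$. For the difference we use $d\xi=\frac h2|\xi|^{d-2}ds\,d\theta$ and $\int\langle s\rangle^{-2}\min(1,h|s|)ds\lesssim h\ell$. The region $|\xi|>2$ contributes $O(h\|f\|_{L^1})$. This proves (\ref{avg}).

The operator $\bA^0-\bS$ is built from smooth functions of $x$ and Fourier multipliers, and $f(hD)\Op(G)=\Op(f(\xi+hD_x)G)$. In particular $-h^2\Delta-1$ produces the symbol
\[
(|\xi|^2-1)G-2ih\xi\cdot\nabla_xG-h^2\Delta_xG .
\]
The other terms multiply $G$ by their principal symbols, up to $O(h^2\langle\xi\rangle^2w)$. In the terms of order $h$ we replace $\xi$ by $\xi/|\xi|$, at the cost $O(h||\xi|-1|\langle\xi\rangle w)$. All these errors are $O(h)$. Thus
\[
(\bA^0-\bS)\Op(G)=1+\Op(O(h)).
\]
By (\ref{op}) the right side is invertible on $\cE^*$. The operator $\bA^0-\bS$ has index zero, being a compact perturbation of $\tilde\bA$ with $Y=0$. So it is invertible, and $\|\bG-\Op(G)\|_\cE\lesssim h$. Finally (\ref{dyson}) follows from (\ref{S}) and from (\ref{avg}) with $f=\Phi(\xi-\cdot)$.
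\end{proof}

The same proof with $\chi=0$, $\eta=0$, $a=0$ gives the nontrapping bound
\begin{equation}\label{free}
\|(A^0)^{-1}\|_{L^2\to H^2_h}\lesssim h^{-1}.
\end{equation}

\subsection{The free model}
Let $\mathfrak h$ be the complex Hilbert space spanned by the random variables $V(x)$, and $\mathcal F=\bigoplus_{n\ge0}\mathfrak h^{\otimes n}$ the full Fock space. For $u\in L^2$ we regard $Yu$ as an element of $L^2\otimes\mathfrak h$. On $L^2\otimes\mathcal F$ define
\[
\cc(u\otimes\phi)=(Yu)\otimes\phi,\qquad Y_{\rm free}=\cc+\cc^* .
\]
If $Y=\sum\gamma_iY_i$ with independent standard Gaussians $\gamma_i$, this replaces the $\gamma_i$ by a free semicircular family. We use the subscript for the same substitution in any Gaussian operator, and write $\langle\cdot\rangle_0$ for the compression to the vacuum $n=0$. For deterministic $T$ we have $\cc^*T\cc=\cS[T]$. In particular $\|\cc\|^2_{L^2\to\cE^*}\lesssim h\ell$. Put
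\[
\Lambda=\ell\,(1+\|a\|_\infty/\eta)\lesssim\ell/\eta .
\]

\begin{prop}\label{freemodel}
Let $h^{1/2}\le\eta\le1$. Then $\bA^0+\bE-Y_{\rm free}$ is invertible. Its inverse has $\cE$-norm $O(\Lambda^3)$ and vacuum compression $\bG$.
\end{prop}

\begin{proof}
We use the factorization, familiar in free probability (cf.\ \cite{Leh}),
\begin{equation}\label{fact}
\bA^0+\bE-Y_{\rm free}=(1-\cc^*\bG)\,\bG^{-1}(1-\bG\cc).
\end{equation}
On $L^2$ we have $\|(\bG\cc)^n\|^2=\|\cT^n(1)\|$, where $\cT(T)=\cS[\bG^*T\bG]$. This map preserves order.

Let $N=\im(J\bS)$. The symbol $\im(Jm)$ is diagonal, with entries between $0$ and $C\|a\|_\infty$, because the Hermitian part of $Jg$ is $\operatorname{diag}(2b,2a)/(1+ab)$. The sharp G\aa rding inequality gives
\[
-Ch^2\chi^2\le N\le Ch(\|a\|_\infty+h)\chi^2 .
\]
Since $\im(J\bG^{-1})=-\eta K-N$, we have $\bG^*(\eta K+N)\bG=\im(J\bG)$. Applying $\cS$ and using (\ref{dyson}),
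\[
\cT(\eta K+N)\le N+Ch^2\ell\chi^2 .
\]
Choose $c_1>0$ with $c_1\chi^2\le B^*B+(1-\psi(hD))^2$. By (\ref{S}),
\[
\cT\big((1-\psi(hD))^2\big)\lesssim h\ell\chi^2,\qquad\cT(1)\lesssim\ell\chi^2 .
\]
Hence $N_1=N+c_1\eta h\chi^2$ satisfies, with $\Lambda_1=1+\|a\|_\infty/\eta$,
\[
\tfrac12c_1\eta h\chi^2\le N_1\le C\Lambda_1\eta h\chi^2,\qquad
\cT(N_1)\le N_1-\tfrac12c_1\eta h\chi^2\le(1-c/\Lambda_1)N_1 .
\]
It follows that $\|\cT^{n+1}(1)\|\lesssim\ell\Lambda_1(1-c/\Lambda_1)^n$. So $\sum(\bG\cc)^n$ converges on $L^2$, with norm $O(\ell^{1/2}\Lambda_1^{3/2})$.

The identity $(1-\bG\cc)^{-1}=1+\bG\cc(1-\bG\cc)^{-1}$ and the bound $\|\bG\cc\|_{L^2\to\cE}\lesssim(h\ell)^{1/2}$ show that its norm on $\cE$ is $O(\ell\Lambda_1^{3/2})$. The adjoint of $1-\cc^*\bG$ is treated in the same way, with $\im(\bS J)$ in place of $N$. The inverse of (\ref{fact}) is therefore $\sum_{n,n'}(\bG\cc)^n\bG(\cc^*\bG)^{n'}$. Only the term $n=n'=0$ has a nonzero vacuum compression.
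\end{proof}

\subsection{Passing to the random medium}
Let $H=H_0+\sum\gamma_iH_i$ be a Hermitian Gaussian matrix of size $n_0$, and set
\[
\varsigma(H)^2=\Big\|\sum H_i^2\Big\|,\qquad v(H)^2=\sup_{\|T\|_{HS}\le1}\sum|\tr H_iT|^2 .
\]
We quote three facts from \cite{BBH}. The first is classical, and the others follow from Theorems 2.1 and 2.8 there. The constant $C$ is universal.
\begin{itemize}
\item[(F1)] $\|H_{\rm free}-H_0\|\le2\varsigma$, and $\|H-H_0\|\le C\varsigma(\sqrt{\log n_0}+t)$ with probability at least $1-e^{-t^2}$.
\item[(F2)] With probability at least $1-e^{-t^2}$, the spectrum of $H$ lies within $C(\sqrt{\varsigma v}\,(\log n_0)^{3/4}+vt)$ of that of $H_{\rm free}$.
\item[(F3)] $\|\IE(H-i\tau)^{-1}-\langle(H_{\rm free}-i\tau)^{-1}\rangle_0\|\le C\varsigma^2v^2\tau^{-5}$ for $\tau>0$.
\end{itemize}
In this subsection we identify $\cE^*$ with $\cE$. Then $Y$ is a self-adjoint operator on $\cE$, unitarily equivalent to $w^{1/2}Yw^{1/2}$ on $L^2$.

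By the quantitative Rellich theorem there is an orthogonal projection $\Pi$ in $\cE$, of rank at most $h^{-C}$, with $\|1_\IB(1-\Pi)\|_{\cE\to L^2}\le h^2$. Compression by $\Pi$ changes $\bS$, $Y_{\rm free}$ and, on $\cG$, also $Y$ by $O(h)$.

\begin{lemma}\label{split}
There is a centered Hermitian Gaussian matrix $Y'$ on the range of $\Pi$, linear in $V$, with $\varsigma(Y')\lesssim\ell^{1/2}$ and $v(Y')\lesssim h^{1/7}$, such that $\|Y_{\rm free}-Y'_{\rm free}\|_\cE\lesssim h^{1/8}$. With overwhelming probability also $\|Y-Y'\|_\cE\lesssim h^{1/8}$.
\end{lemma}

\begin{proof}
Split $Y=Y_{\rm lo}+Y_{\rm hi}$ according to whether the frequency $q$ of $V$ satisfies $|q|\le h^{1/3}$ or not. With $p_0=1_{|hD|\le2}$ put
\[
Y'=\Pi\big(p_0Y_{\rm hi}+(1-p_0)Y_{\rm hi}p_0\big)\Pi .
\]
By (\ref{S}), $\varsigma(Y)^2\lesssim\ell$. The two pieces left out of $Y'$ satisfy
\[
\varsigma(Y_{\rm lo})^2\lesssim\sup_\xi\int_{|q|\le h^{1/3}}w(\xi-q)\,dq\lesssim h^{1/3}\ell,\qquad
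\varsigma\big((1-p_0)Y_{\rm hi}(1-p_0)\big)^2\lesssim h .
\]
The first estimate uses $d\ge2$. Now (F1) with $t=\ell$ gives all claims except the one on $v$.

Multiplication by $\chi$ is bounded on $\cE$. In each term of $Y'$ we place it on the side opposite to $p_0$ and absorb it into the test matrix $T$. If $T(\xi,\xi')$ is the kernel in Fourier variables, it remains to bound
\[
h\int_{|q|>h^{1/3}}\Phi(q)\Big|\int_{|\xi|\le2}T(\xi-q,\xi)\sqrt{w(\xi)w(\xi-q)}\,d\xi\Big|^2dq .
\]
By the Cauchy--Schwarz inequality this gives
\[
v(Y')^2\lesssim h\sup_{|q|>h^{1/3}}\int_{|\xi|\le2}w(\xi)w(\xi-q)\,d\xi .
\]
The region $|\xi|<1/2$ contributes $O(\ell)$ to the integral. On a sphere $|\xi|=r\in[1/2,2]$ the cosine $t$ of the angle between $\xi$ and $q$ has density $\lesssim(1-t^2)^{-1/2}$, and $|\xi-q|^2$ is affine in $t$ with slope $-2r|q|$. So the spherical mean of $w(\xi-q)$ is $O((h|q|)^{-1/2}\ell)$. The radial integral of $w$ is $O(\ell)$. Hence $v(Y')^2\lesssim h^{1/3}\ell^2$.
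\end{proof}

\begin{prop}\label{true}
There are absolute constants $c_0,C_*>0$ with the following property. Let $\eta=h^{c_0}$, $|\zeta|\le L$, and let $\Theta$ be a deterministic trace class operator on $\cE\oplus\cE$. With overwhelming probability, uniformly in $\zeta$ and $\Theta$, $\bA$ is invertible and
\[
\|\bA^{-1}\|_\cE\lesssim\Lambda^{C_*}\le h^{-1/60},\qquad|\tr\Theta(\bA^{-1}-\bG)|\lesssim h^{1/60}\|\Theta\|_1 .
\]
\end{prop}

\begin{proof}
All powers of $\Lambda$ below are absolute, and we take $c_0<1/2$ so small that each of them is at most $h^{-1/60}$. Let $X=Y'-\Pi\bS\Pi$. By Lemma~\ref{split} and $\|\bE\|_\cE\lesssim h\ell$,
\begin{equation}\label{near}
\bA=\bG^{-1}-X+O(h^{1/8}),\qquad\bA^0+\bE-Y_{\rm free}=\bG^{-1}-X_{\rm free}+O(h^{1/8}).
\end{equation}
Consider the finite Gaussian matrices
\[
Z=\begin{pmatrix}1&-\Pi\bG\Pi\\-X&1\end{pmatrix},\qquad H=\begin{pmatrix}0&Z\\Z^*&0\end{pmatrix}.
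\]
The matrix $Z$ is invertible exactly when $\bG^{-1}-X$ is, and then
\begin{equation}\label{lin}
\begin{aligned}
(\bG^{-1}-X)^{-1}&=\bG+\bG(Z^{-1})_{21}\bG,\\
(1-\Pi\bG X)^{-1}&=1+\Pi(\bG^{-1}-X)^{-1}X .
\end{aligned}
\end{equation}
The same holds in the free model. Proposition~\ref{freemodel}, (\ref{near}) and the second identity give $\|H_{\rm free}^{-1}\|\lesssim\Lambda^C$.

Now $\varsigma(H)\lesssim\ell^{1/2}$ and $v(H)\lesssim h^{1/7}$. By (F2) with $t=\ell$, $\|H^{-1}\|\lesssim\Lambda^C$ with overwhelming probability. With (\ref{near}) and (\ref{lin}) this bounds $\bA^{-1}$.

Take $\tau=h^{1/30}$. Replacing $H^{-1}$ by $(H-i\tau)^{-1}$ costs $O(\tau\Lambda^C)$ in norm, and likewise in the free model. For a deterministic matrix $T$, the function $\tr T(H-i\tau)^{-1}$ of the Gaussian coordinates has Lipschitz constant at most $v(H)\tau^{-2}\|T\|_1$. Gaussian concentration and (F3) therefore give
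\[
\big|\tr T\big(H^{-1}-\langle H_{\rm free}^{-1}\rangle_0\big)\big|\lesssim h^{1/30}\Lambda^C\|T\|_1
\]
with overwhelming probability. The second claim follows from (\ref{near}), (\ref{lin}) and Proposition~\ref{freemodel}.
\end{proof}

We can now finish the proof of Theorem~\ref{thm1}. Observe that
\begin{equation}\label{sub}
\cC(a)=\sigma a-\bar\sigma a-\int_\IS\sigma(\theta,\theta')\frac{(a'-a)^2b'}{1+a'b'}\,d\theta' .
\end{equation}
A solution of (\ref{reg}) is $O(\eta)$ where a ray enters $\IB$, and $\kappa=0$ on $\IB$. So $a\le\cK_\al a+C\eta$ on $\IB\times\IS$. For $\al\le\al_0<\al_c$ we iterate this inequality and obtain $a\lesssim\eta$, first on $\IB$ and then everywhere.

Thus $\Lambda\lesssim\ell$, and Proposition~\ref{true} gives $\|\bA^{-1}\|_\cE\lesssim\ell^{C_*}$. With overwhelming probability this holds at all points of an $\eta$-net of $\{|\zeta|\le L,\ \al\le\al_0\}$. Moving $\zeta$ by $\eta$ and deleting the off-diagonal entries changes $\bA$ by $O(\eta)$ in the $\cE$-norm. Hence $A$ is invertible throughout that set. \qed

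\section{Proof of Theorem~\ref{thm2}}

\subsection{Existence}
Write $\cK=\cK_\al$. Let $f\ge0$ be continuous and not identically zero on $\Omega\times\IS$. Since $\sigma>0$, the function $\chi^2\sigma f$ is positive on some open set for all directions. Every point of $\IB$ sees this set, so $\sigma\cK f>0$ on $\IB\times\IS$. By compactness,
\begin{equation}\label{doeb}
\cK^2f\ge c_f\,\cK1,\qquad c_f>0 .
\end{equation}

Solutions of (\ref{nl}) extend to solutions of (\ref{reg}) with $\eta=0$, for any $L\ge\max(8,|\al|)$. Let $a$ solve (\ref{reg}), with $a\not\equiv0$ on $\Omega\times\IS$, and let $\bar a=\sup_{\IB\times\IS}a$. We have
\[
\cC(a)\ge(1+\bar a^2)^{-1}\sigma a-(1+\bar a^2)\bar\sigma a .
\]
So if $\eta=0$ or $\bar a\le1$, then $a\ge e^{-C\bar a^2}\cK a$ on $\IB\times\IS$. With (\ref{doeb}) this gives
\begin{equation}\label{low}
a\ge c\,\cK1,\qquad r_\al\le e^{C\bar a^2}.
\end{equation}

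For $\eta>0$ the solutions are positive on $\IB\times\IS$. If $\al>\al_c$, then (\ref{low}) keeps $\bar a$ away from zero. By Lemma~\ref{exist} a subsequence converges, as $\eta\to0$, to a nonzero solution of (\ref{nl}).

Conversely, let $a$ be a nonzero solution of (\ref{nl}). By (\ref{sub}), $e=\cK a-a\ge0$, so $\al\ge\al_c>0$. Together with (\ref{low}) this also shows
\begin{equation}\label{comp}
a(x,\theta)\asymp\int_0^\infty\chi^2(x-t\theta)\,dt .
\end{equation}
Next, \emph{$a$ cannot be independent of $\theta$ on an open subset of $\Omega$}. Otherwise $\pm\tg a=\al a$ there, whereas $\al a>0$. Hence $e\not\equiv0$ on $\Omega\times\IS$. By (\ref{doeb}), $\cK^3a\ge(1+c)\cK^2a$, and so $\al>\al_c$.

\subsection{Uniqueness and monotonicity}
By (\ref{comp}), on each line the set where $ab>0$ is the open segment between the first entry into $\Omega$ and the last exit. On it put
\[
\rho=\frac{ab}{1+ab},\qquad\lambda=\frac12\log\frac ab,\qquad p=\sqrt{\rho(1-\rho)} .
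\]
Note that $\lambda$ is odd in $\theta$. Using $a/(1+ab)=pe^\lambda$ and $b/(1+ab)=pe^{-\lambda}$, the equations for $a$ and $b$ become
\begin{equation}\label{ham}
\tg\lambda=\al+\cH_\rho,\qquad\tg\rho=-\cH_\lambda .
\end{equation}
The subscripts denote variational derivatives in $L^2(\IS)$, at fixed $x$, of
\[
\cH=\chi^2\iint\sigma(\theta,\theta')\Big[H_0(\rho,\rho')+pp'\big(\cosh(\lambda-\lambda')-1\big)\Big]d\theta\,d\theta',
\]
where $H_0=pp'+\rho\rho'-(\rho+\rho')/2$.

The functional $\cH$ is convex in $\lambda$. It is also concave in $\rho$. Indeed $pp'$ is a geometric mean of concave functions. As for $H_0$, write $1-2\rho=\cos\vartheta$, so that $4H_0=\cos(\vartheta-\vartheta')-1\le0$. The Hessian of $H_0$ in $(\rho,\rho')$ is
\[
\begin{pmatrix}-\sin\vartheta'/\sin^3\vartheta&\cos(\vartheta-\vartheta')/(\sin\vartheta\sin\vartheta')\\
\cos(\vartheta-\vartheta')/(\sin\vartheta\sin\vartheta')&-\sin\vartheta/\sin^3\vartheta'\end{pmatrix}.
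\]
It is negative semidefinite, and definite unless $\rho=\rho'$.

We now use the monotonicity argument of \cite{LL}. Let $a_1,a_2$ be nonzero solutions for $\al_1,\al_2$, and let $\delta$ denote the difference of the corresponding quantities. By (\ref{comp}), $\delta\lambda$ is bounded and $|\delta\rho|\lesssim\min(\rho_1,\rho_2)$. So $\delta\rho\,\delta\lambda$ has a bounded derivative along each segment and vanishes at its ends. Integrating this derivative and using (\ref{ham}), we find
\begin{equation}\label{mono}
\delta\al\iint\delta\rho=\int_\Omega\int_0^1\big(\cH_{\lambda\lambda}[\delta\lambda,\delta\lambda]-\cH_{\rho\rho}[\delta\rho,\delta\rho]\big)\,dt\,dx\ge0 .
\end{equation}
The Hessians are evaluated along the linear interpolation of $(\rho,\lambda)$, and the mixed terms have cancelled.

Suppose that (\ref{mono}) vanishes. Then $\delta\lambda$ is independent of $\theta$ on $\Omega$, hence zero because it is odd. If $\delta\rho(x,\theta)\ne0$ at some $x\in\Omega$, the Hessian of $H_0$ forces $\rho_1(x,\cdot)$ and $\rho_2(x,\cdot)$ to be constant. On the diagonal $pp'=\rho(1-\rho)$ is strictly concave, so $\lambda(x,\cdot)$ is constant too. Then $a_1$ is independent of $\theta$ on an open set, which we have excluded.

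Thus $a_1=a_2$ on $\Omega\times\IS$. The equation then gives $\al_1=\al_2$ and $a_1=a_2$ everywhere. This proves uniqueness and the strict monotonicity of $n$.

Uniqueness, Lemma~\ref{exist} and (\ref{low}) show that $n$ is continuous. They also show that, for every $\al$ and any choice of solutions of (\ref{reg}),
\begin{equation}\label{neta}
n_\eta(\al):=\int_{\IR^d}\int_\IS\frac{ab}{1+ab}\,d\theta\,dx\longrightarrow n(\al)\qquad\hbox{as }\eta\to0 .
\end{equation}
Here $ab=0$ for $|x|>3$, so $n_\eta$ is uniformly bounded.

\subsection{The total mass}
Let $\rho_*=\sin^2\varphi$ with $\varphi\in C_c^\infty(\Omega)$, $0\le\varphi\le\pi/2$. Concavity in $\rho$, convexity in $\lambda$ and $\cH(\rho,0)\le0$ give
\[
\cH(\rho_*,\lambda)\le\int_\IS\big[\lambda\cH_\lambda+(\rho_*-\rho)\cH_\rho\big]d\theta
=\int_\IS\big[\rho_*\tg\lambda-\tg(\rho\lambda)-\al(\rho_*-\rho)\big]d\theta .
\]
By (\ref{comp}), $\tg(\rho\lambda)$ is integrable and $\rho\lambda$ vanishes at the ends of each segment. Since $\lambda$ is odd, $\cH(\rho_*,\lambda)\ge c\chi^2p_*^2\int\lambda^2d\theta$, where $p_*=\sin\varphi\cos\varphi$. Also $\nabla\rho_*=2p_*\nabla\varphi$. Integrating in $x$ by parts and completing the square, we obtain
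\[
n(\al)\ge|\IS|\int\sin^2\varphi\,dx-\frac C\al\int\frac{|\nabla\varphi|^2}{\chi^2}\,dx .
\]
Hence $\lim_{\al\to\infty}n(\al)\ge|\Omega||\IS|$. If $\Omega$ is convex, then $\rho=0$ outside $\Omega$ and the reverse inequality is clear. \qed

\section{Proof of Theorem~\ref{thm3}}

From now on $\eta=h^{c_0}$. As $L$ is arbitrary and the measures are positive, it suffices to treat smooth $f$ supported in the disc $\mathbb D=\{|\zeta|<L/2\}$.

\subsection{The determinants}
For $V$ as in Lemma~\ref{coer} define
\[
M=1+ihB\tA^{-1}B^*,\qquad u=\log|\det M|=\log|\det(A\tA^{-1})| .
\]
The function $\det M$ is holomorphic in $\zeta$, and its zeros are the resonances, with multiplicity. Hence
\begin{equation}\label{count}
\sum_jf(\zeta_j)=\frac1{2\pi}\int u\,\Delta f\,d^2\zeta .
\end{equation}
Away from the resonances, $M^{-1}=1-iR$ with $R=hBA^{-1}B^*$. Lemma~\ref{coer} gives $u\lesssim h^{-d}$ for $|\zeta|\le L$, and $u(2i)\gtrsim-h^{-d}$. Since $u$ is subharmonic,
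\begin{equation}\label{L2}
\|u\|_{L^2(\mathbb D)}\lesssim h^{-d}.
\end{equation}

The regularized determinant is
\[
u_\eta=\tfrac12\log\det\big(M^*M+\eta^2(1-M)^*(1-M)\big),\qquad\nu=\eta\,\partial_\eta u_\eta .
\]
The operator inside the determinant is at least $\eta^2/2$. So $u_\eta$, $\nu$ and their Lipschitz constants in $\zeta$ and in $V\in L^\infty$ are at most $h^{-C}$. From $1-M=-iRM$ we get
\[
u_\eta-u=\tfrac12\log\det(1+\eta^2R^*R),\qquad\nu=\tr\frac{\eta^2R^*R}{1+\eta^2R^*R},\qquad e^{2u_\eta}=\det(\bA\tilde\bA^{-1}).
\]
The first two formulas and the inequality $\log(1+x)\le\frac x{1+x}(1+\log(1+x))$ give
\begin{equation}\label{diff}
0\le u_\eta-u\le C\nu\log(2+\|R\|).
\end{equation}
The third gives $2\nu=-i\eta\tr(KJ\bA^{-1})$. The trace norm of $K$ on $\cE$ is $O(h^{1-d}\ell)$. By Proposition~\ref{true} and $\|\bG\|_\cE\lesssim1$, for each $\zeta$ we have with overwhelming probability
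\begin{equation}\label{nu}
\nu\le C\eta\ell\,h^{1-d}.
\end{equation}

\subsection{Removal of the regularization}
To use (\ref{diff}) we need a bound on $R$ in a region full of resonances. We shall obtain it at one well chosen potential near $V$.

Let $|\cdot|$ be the Cameron--Martin norm of the field $V(\cdot/h)$. It dominates a fixed multiple of the supremum norm. By Assumption~2 it is at most $h^{-C}$ times a fixed Sobolev norm. We write $V+t$ for the potential obtained by adding $t(x)$ to $V(x/h)$, and $\partial^2$ for the second derivative with respect to $t$.

\begin{lemma}\label{hess}
There is a deterministic real subspace $\mathcal V$ of the Cameron--Martin space, of dimension at most $h^{-C}$, with the following property. Let $V$ be as in Lemma~\ref{coer}, let $\det M\ne0$, and suppose that
\[
|\partial^2\log\det M[t,t]|\le\Xi|t|^2\qquad\hbox{for all }t\in\mathcal V ,
\]
where $\Xi\ge1$. Then $\|R\|\le h^{-C}\Xi$.
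\end{lemma}

\begin{proof}
Let $s=\|M^{-1}\|$ and write
\[
A^{-1}=\tA^{-1}+T,\qquad T=-ih\tA^{-1}B^*M^{-1}B\tA^{-1},\qquad\|T\|_1\le h^{-C}s .
\]
The function $y=\tA^{-1}B^*f$ solves $Ay=B^*(f+ihBy)$. This is an elliptic equation with a bounded potential and a smooth right side. Interior $W^{2,p}$ estimates give $\|y\|_{C^1(\IB)}\le h^{-C}\|f\|$, and the same holds for $\tA^*$. So the kernel $T(x,x')$ has Lipschitz norm at most $h^{-C}s$ on $\IB\times\IB$.

Let $Y_1=1_{\chi\ge h}Y$. By (\ref{free}), $A+Y_1$ has an inverse $R_1$ of norm $O(h^{-1})$, and
\[
A^{-1}=R_1+R_1Y_1R_1+R_1Y_1A^{-1}Y_1R_1 .
\]
Hence $s\le h^{-C}(1+\|1_{\chi\ge h}T1_{\chi\ge h}\|)$. Either $s\le h^{-C}$ and we are done, or there are points $x_0,x_0'\in\{\chi\ge h\}$ with $|T(x_0,x_0')|\ge h^Cs$. In that case, for a fixed $C_2$, the function $\chi(x)\chi(x')T(x,x')^2$ varies by less than a tenth of its value within distance $h^{C_2}$ of $(x_0,x_0')$.

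Cover $\IB$ by a grid of mesh $h^{C_2+1}$. In each cell place a rescaled nonnegative smooth bump $t_i$ of integral one. Let $\mathcal V$ be their span; then $|t_i|\le h^{-C}$. We have
\[
\partial^2\log\det M[t_i,t_j]=-h\tr\big(A^{-1}\chi t_iA^{-1}\chi t_j-\tA^{-1}\chi t_i\tA^{-1}\chi t_j\big).
\]
The terms linear in $T$ are $O(h^{-C}s)$.

Now we use reciprocity. The operator $A$ is symmetric for the bilinear pairing given by the complex volume form of the contour, which is $dx$ on $\IB$. So the kernel of $A^{-1}$ is symmetric on $\IB\times\IB$, and there $T$ differs from its transpose by an operator of norm $O(h^{-1})$. It follows that
\[
\partial^2\log\det M[t_i,t_j]=-h\iint(\chi t_j)(x)\,(\chi t_i)(x')\,T(x,x')^2dx\,dx'+O(h^{-C}s).
\]
Choose the cells containing $x_0$ and $x_0'$, and polarize the hypothesis. We get $h^Cs^2\le h^{-C}(\Xi+s)$, which proves the lemma.
\end{proof}

\begin{prop}\label{remove}
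$\displaystyle\IE\Big[1_\cG\int_{\mathbb D}(u_\eta-u)\,d^2\zeta\Big]=o(h^{1-d})$.
\end{prop}

\begin{proof}
Fix a large integer $n$. Call $(\zeta,V)$ \emph{regular} if $V\in\cG$, $u\ge-h^{-n-d}$ and (\ref{nu}) holds. By (\ref{L2}) the other pairs have measure $O(h^n)$ for $d^2\zeta\otimes\mathbb P$.

Fix a regular pair. Let $\delta=h^{n'}$, with $n'\ge n$ so large that $u_\eta$ and $\nu$ vary by at most $1$ over the potentials $V+t$ with $t\in\mathcal V\otimes\IC$, $|t|\le\delta$. On this ball
\[
U(t)=u(V+t)-u_\eta(V)-1\le0 ,
\]
and $U$ is the logarithm of the modulus of a holomorphic function.

\emph{Step 1: one good complex point.} Let $t_*$ maximize $U(t)-\Xi|t|^2$ over the ball, where $\Xi=\delta^{-2}h^{-n-d-1}$. Comparison with $t=0$, using $u\lesssim h^{-d}$, gives $|t_*|\le\delta/10$. The maximum is thus interior, and $\det M\ne0$ there.

The second derivative test gives $\re\,\partial^2\log\det M[t,t]\le2\Xi|t|^2$ at $t_*$, for all complex $t$. Multiplying $t$ by a phase, we may replace the real part by the modulus. Lemma~\ref{hess} now bounds $\|R(V+t_*)\|$ by a power of $1/h$. By (\ref{diff}) and (\ref{nu}),
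\[
U(t_*)\ge-\Upsilon,\qquad\Upsilon=C_n\eta\ell^2h^{1-d}.
\]

\emph{Step 2: one good real point.} The function $z\mapsto U(\re t_*+z\im t_*)$ is subharmonic and nonpositive on $|z|<9$, and it is at least $-\Upsilon$ at $z=i$. By the two-constants theorem it is at least $-C\Upsilon$ somewhere on $[-1,1]$. This gives $t_1\in\mathcal V$ with $|t_1|\le\delta/5$ and $U(t_1)\ge-C\Upsilon$.

\emph{Step 3: most real points are good.} Let $t$ be uniformly distributed in the ball of radius $3\delta/10$ in $\mathcal V$, independently of $V$. Use polar coordinates $t=t_1+re$. Given $e$, the radius $r$ ranges over an interval $[0,r_e]$ with $\delta/10\le r_e\le\delta/2$. Its density is at most $10\dim\mathcal V/\delta$.

Cartan's lemma, applied to $z\mapsto U(t_1+ze)$ on $|z|<4\delta/5$, shows that
\[
\big|\{r\in[0,\delta/2]:U(t_1+re)<-y\Upsilon\}\big|\le C\delta e^{-cy},\qquad y>0 .
\]
Take $y=C_n\ell$. Then, except with probability $O(h^n)$ in $t$,
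\begin{equation}\label{good}
(u_\eta-u)(V+t)\le C_n\eta\ell^3h^{1-d}.
\end{equation}

By the Cameron--Martin formula, the laws of $V+t$ and $V$ are within $\delta$ in total variation. So (\ref{good}) holds at $V$ itself, outside a set of pairs $(\zeta,V)$ of measure $O(h^n)$. By (\ref{L2}) and the Cauchy--Schwarz inequality, that set contributes $O(h^{n/2-C})$ to the expectation, with $C$ independent of $n$. We take $n>2C$ and recall that $\eta\ell^3\to0$.
\end{proof}

\subsection{Identification of the limit}
Differentiating $e^{2u_\eta}=\det(\bA\tilde\bA^{-1})$ we obtain
\[
\partial_\zeta u_\eta=-\frac h2\tr\mathbf T_{11},\qquad\mathbf T=\bA^{-1}-\tilde\bA^{-1}=ih\bA^{-1}B^*(\eta J-J_3)B\tilde\bA^{-1}.
\]
We localize this trace, on the event of Proposition~\ref{true}. With $\phi(x)=\psi(x/\ell^2)$ write
\[
1=\Theta+(1-\psi^2(hD))+\psi(hD)(1-\phi^2)\psi(hD),\qquad\Theta=\psi(hD)\phi^2\psi(hD).
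\]

The Hilbert--Schmidt norm of $B^*:L^2\to\cE^*$ is $O((h^{-d}\ell)^{1/2})$. By Proposition~\ref{true} and (\ref{tA}), the second term contributes to the trace at most
\[
Ch\,\|1_{|hD|>2}\bA^{-1}B^*\|_{HS}\,\|B\tilde\bA^{-1}1_{|hD|>2}\|_{HS}
\lesssim h\cdot h^{-1/60-d/2}\ell^{1/2}\cdot h^{-1/2-d/2}\ell=o(h^{-d}).
\]

The third term contributes less than any power of $h$. Indeed, $y=\tA^{-1}B^*f$ solves $A^0y=B^*f+iKy+Yy$, and the right side is $O(h^\infty)\|f\|$ outside $|x|\le4$. Conjugation by $e^{c\langle x\rangle}$ changes $A^0$ by $O(ch)$, so it preserves (\ref{free}) for small $c$. Hence $y=O(h^\infty)\|f\|$ in $L^2(|x|>\ell^2)$. The same holds for $\tA^*$, and $\psi(hD)$ is pseudolocal.

In the first term, $\tr\Theta\tA^{-1}$ is holomorphic in $\zeta$. The trace norm of $\Theta$ on $\cE$ is $O(h^{-d}\ell^C)$. So Proposition~\ref{true} and Lemma~\ref{mean} give
\[
(2\pi h)^d\tr\Theta(\bA^{-1})_{11}=\iint\phi^2(x)\psi^2(\xi)G_{11}(x,\xi)\,d\xi\,dx+o(1)=c_h-i\pi n_\eta(\al)+o(1).
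\]
Here we used (\ref{avg}) and $g_{11}=1-2ab/(1+ab)$, and $c_h$ does not depend on $\zeta$. Altogether, on $\cG$,
\[
h^{d-1}\partial_\zeta u_\eta=\frac{i\pi}{2(2\pi)^d}\,n(\al)+\hbox{(a holomorphic function of $\zeta$)}+e_h(\zeta).
\]
The error $e_h$ is always at most $h^{-C}$. With overwhelming probability it is at most $C|n_\eta(\al)-n(\al)|+o(1)$. By (\ref{neta}) and dominated convergence, $\IE[1_\cG\int_{\mathbb D}|e_h|\,d^2\zeta]\to0$.

Recall that $\Delta=4\partial_\zeta\partial_{\bar\zeta}$ and $\partial_{\bar\zeta}=\frac12(\partial_\omega-i\partial_\al)$. The holomorphic term integrates to zero against $\partial_{\bar\zeta}f$. So (\ref{count}) and Proposition~\ref{remove} yield, in probability,
\[
h^{d-1}\sum_jf(\zeta_j)=-\frac2\pi h^{d-1}\int\partial_{\bar\zeta}f\,\partial_\zeta u_\eta\,d^2\zeta+o(1)
\longrightarrow-\frac1{2(2\pi)^d}\iint n(\al)\,\partial_\al f\,d\omega\,d\al .
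\]
An integration by parts in $\al$ gives (\ref{weyl}). \qed

\end{document}
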